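\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathcal W}
\newcommand{\sk}{\mathfrak c}
\newcommand{\Lef}{\operatorname{Lef}_w}
\newcommand{\Val}{\operatorname{Val}_w}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\w}[1]{\mathbf{#1}}

\title[Lefschetz fibrations with few singular fibers]{On Lefschetz fibrations with few singular fibers and two questions of Bai and C\^ot\'e}
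\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Weinstein manifold of dimension $2n$ admits, up to deformation, a Lefschetz fibration with Weinstein fibers which has at most $2n+1$ singular fibers. This is a symplectic counterpart of Belyi's theorem. The bound cannot be lowered below $n+1$.

We also take up two quantitative questions of Bai and C\^ot\'e. For every closed connected $n$-manifold $M$, we construct a Lefschetz fibration on $T^*M$ with at most $n+1$ critical points. We also construct a Weinstein structure on $T^*M$ whose skeleton meets a Hamiltonian image of itself transversally in at most $n+1$ points. Both numbers are optimal when $M$ is aspherical. In particular, neither is bounded below by the Betti numbers of $M$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Giroux and Pardon \cite{GP} proved that every Weinstein manifold is, up to deformation, the total space of a Lefschetz fibration with Weinstein fibers. Their proof uses Donaldson's asymptotic method and gives no control on the size of the fibration. Bai and C\^ot\'e \cite{BC} asked how small such a fibration can be, and they obtained lower bounds from the Rouquier dimension of the wrapped Fukaya category. In this paper we prove upper bounds which depend only on the dimension.

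We consider three invariants of a Weinstein manifold $X$, taken up to deformation.
\begin{itemize}
\item $\Lef(X)$ is the least number of critical \emph{points} of a Lefschetz fibration on $X$ with Weinstein fibers.
\item $\Val(X)$ is the least number of critical \emph{values}, that is, of singular fibers. A singular fiber may have several nodes, so $\Val(X)\le\Lef(X)$.
\item $\Int(X)$ is the least cardinality of $\sk\cap\phi(\sk)$. Here $\sk$ is the skeleton of a Weinstein form in the given deformation class with properly embedded cocores, and $\phi$ is a compactly supported Hamiltonian diffeomorphism. All intersections must be transverse and lie in cores of critical handles.
\end{itemize}
We first bound $\Val$ for all Weinstein manifolds. We then study all three invariants for cotangent bundles.

\subsection{A symplectic Belyi theorem}

\subsubsection{Motivation}
A manifold may need many Morse critical points, but by Smale's rearrangement theorem it never needs more than $\dim+1$ critical values. A curve over $\overline{\mathbb Q}$ may need many ramification points, but by Belyi's theorem \cite{Bel} it never needs more than three branch points.

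For Lefschetz fibrations, the number of critical values matters for Floer theory: Hanlon--Hicks--Lazarev \cite[\S4.4]{HHL} showed that the diagonal dimension of the wrapped Fukaya category $\W(X)$ is at most $\Val(X)-1$. Smale's argument does not apply here, since two vanishing cycles can have Floer cohomology in any degree and so cannot be sorted by an index. To our knowledge, no bound on $\Val(X)$ in terms of $\dim X$ was known.

\subsubsection{Results}

\begin{theorem}\label{thm:A}
Every Weinstein manifold $X$ of dimension $2n$ satisfies
\[ \Val(X)\le 2n+1. \]
More precisely, any Lefschetz fibration on $X$ with Weinstein fibers can be turned into one with at most $2n+1$ singular fibers by deformations, stabilizations, Hurwitz moves and cyclic permutations.
\end{theorem}

No polarization or other topological hypothesis is needed. A \emph{positive multitwist} is a product of right-handed Dehn twists along pairwise disjoint Lagrangian spheres. Passing to the boundary, and applying the result of \cite{HHL} just quoted, we obtain the following.

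\begin{corollary}
\begin{enumerate}
\item Every Weinstein fillable contact manifold of dimension $2n-1\ge3$ is supported by an open book with Weinstein page whose monodromy is a product of at most $2n+1$ positive multitwists.
\item For every Weinstein manifold $X$ of dimension $2n$, the diagonal dimension of $\W(X)$ is at most $2n$.
\end{enumerate}
\end{corollary}

\begin{example}
Theorem \ref{thm:A} is sharp for $n=1$. A Lefschetz fibration on a surface is a simply branched cover of the disc. The surface retracts onto a graph with one vertex for each sheet and one edge for each critical point. With two critical values this graph has valence at most two, so each component of the surface is a disc or an annulus. In every dimension, Corollary \ref{cor:values} gives $\Val(T^*\mathbb T^n)=n+1$, so the optimal bound does grow linearly with $n$.
\end{example}

\subsubsection{Methods: branched covers of the fiber}
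Here is the idea. Let $f\colon X\to\C$ have fiber $F$. As in Belyi's proof, compose $f$ with a branched cover $p$ of $\C$ which sends all critical values of $f$ to one point and has only two critical values of its own. Then $p\circ f$ has three critical values, but it is singular along entire copies of $F$. By induction, $F$ has a fibration $g$ with few critical values, say $d$. Adding a small multiple of $g$ removes the degeneracy. Suppose that the critical values of $p$ and of this multiple form arithmetic progressions with the same step. Then their sums take only $d+1$ values, and we have $d+2$ critical values in all.

This is not literally possible, because the monodromy of $f$ does not preserve $g$. We carry out the plan on vanishing cycles instead. The geometric input is Seidel's double cover trick \cite[\S18]{Sei}, which lets us move vanishing cycles into different sheets of a branched cover of $F$.

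\subsection{Quantitative problems on cotangent bundles}

\subsubsection{Motivation}
Question 1.5 of \cite{BC} asks for the value of $\Lef(X)$. Question 1.4 asks for the least number of intersections of a skeleton with its Hamiltonian image; our $\Int(X)$ minimizes this over the deformation class.

For $X=T^*M$, both questions suggest Morse theory. A Morse function on $M$ gives a Lefschetz fibration with the same number of critical points, by work of Johns \cite{Joh}, Lee \cite{Lee} and Giroux \cite{Gir}. Any Weinstein Morse function on $T^*M$ has at least $\sum_i b_i(M)$ critical points (see \cite{Laz} for the sharp result). The standard skeleton meets a transverse Hamiltonian image in at least $\sum_i b_i(M)$ points. Nevertheless, we find that both invariants behave like the Lusternik--Schnirelmann category.

\subsubsection{Results}
Let $M$ be a closed connected manifold of dimension $n\ge2$. Let $b(M)$ be the least number of balls from which $M$ can be built, when each ball may be glued along an arbitrary codimension zero piece of its boundary (Definition \ref{def:ball}). Takens \cite{Tak} showed that $b(M)\le n+1$.

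\begin{theorem}[= Theorems \ref{thm:lef} and \ref{thm:skel}]\label{thm:B}
We have
\[ \Lef(T^*M)\le b(M)\le n+1\qquad\text{and}\qquad \Int(T^*M)\le b(M)\le n+1. \]
\end{theorem}

\begin{theorem}\label{thm:C}
Let $\pi=\pi_1(M)$. Both $\Val(T^*M)$ and $\Int(T^*M)$ are at least $j+1$ if either of the following holds:
\begin{enumerate}
\item[(a)] some product of $j$ classes of positive degree in $H^*(M;\F_2)$ is nonzero;
\item[(b)] $H^j(\pi;K)\to H^j(M;K)$ is nonzero for some field $k$ and some $k[\pi]$-module $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:values}
In each of the following cases, $\Lef(T^*M)$, $\Val(T^*M)$ and $\Int(T^*M)$ are all equal to the number shown.
\begin{center}
\begin{tabular}{|l|c|}
\hline
$M$ aspherical of dimension $n$, or $M=\R P^n$ & $n+1$\\
$M=\C P^m$ & $m+1$\\
$M=S^n$ & $2$\\
$M=\#^g(S^1\times S^2)$ with $g\ge1$ & $3$\\
any other closed orientable $3$-manifold & $4$\\
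\hline
\end{tabular}
\end{center}
\end{corollary}

\begin{example}
The cotangent bundle of a surface of genus $g\ge1$ has a Lefschetz fibration with exactly three critical points. The fibration coming from a minimal Morse function has $2g+2$ \cite{OO}.
\end{example}

\begin{example}
On $T^*\mathbb T^n$ there is a Weinstein structure whose skeleton meets a Hamiltonian image transversally in $n+1$ points, whereas the zero section needs $2^n$. Thus the Betti number bound of the Arnold conjecture fails for singular skeleta, and the Rouquier dimension bound of \cite[Prop.~1.14]{BC} is attained. (A Lefschetz fibration on $T^*\mathbb T^n$ with $n+1$ critical points is familiar as the mirror of $\C P^n$.)
\end{example}

\subsubsection{Methods: balls in place of handles}
Takens merges many handles into a single ball with a complicated attaching region. The corresponding real function has a degenerate critical point. We show that this degeneracy can be absorbed on the symplectic side. For Lefschetz fibrations, the topology of the attaching region goes into the fiber, and the ball costs one node. For skeleta, it goes into the singularities of the skeleton, and the ball costs one transverse intersection point. The lower bounds come from the ghost lemma, using the fact that thimbles and cocores are discs.

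\subsubsection{What remains open}
We do not know where between $n+1$ and $2n+1$ the optimal constant in Theorem \ref{thm:A} lies for $n\ge2$. Our bounds on critical \emph{points} are proved only for cotangent bundles. They suggest the following question, which we do not settle.

\begin{question}
For $n\ge3$, is there a constant $C_n$ such that $\Lef(X)\le C_n(\mu+1)$ whenever $X^{2n}$ has a Weinstein presentation with $\mu$ critical handles?
\end{question}

\section{Lefschetz fibrations}

\subsection{Notation and conventions}
Liouville manifolds have finite type, and we pass freely between a domain $F$ and its completion $\hat F$. As in \cite{BC}, we work up to Liouville deformation. We call a domain Weinstein if it is deformation equivalent to a Weinstein domain. Lagrangian spheres are exact and parametrized, and $\tau_V$ is the right-handed Dehn twist along $V$.

For a compact manifold $\Sigma$, we write $T^*\Sigma$ for the Liouville domain obtained by rounding the corners of the disc cotangent bundle. The boundary of its zero section is a Legendrian, which we denote by $\partial\Sigma$.

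\subsection{Words and moves}
Give $\hat F\times\C$ the Liouville form $\lambda_F+\frac12r^2d\theta$. Its ideal boundary is the union of the \emph{binding} $\partial F$ and of $\hat F\times S^1$, which carries the contact form $\lambda_F+d\theta$. If $L\subset F$ is Lagrangian with $\lambda_F|_L=df$, its \emph{lift to the page} $\theta_0$ is the Legendrian $\{\theta=\theta_0-f\}$. By applying the negative Liouville flow to $L$, we can make $f$ as small as we wish.

\begin{definition}
A \emph{word} $(F;\w V)=(F;V_1,\dots,V_r)$ is a Liouville domain $F$, called the fiber, with a sequence of Lagrangian spheres. Its \emph{total space} $|F;\w V|$ is obtained from $F\times D^2$ by attaching critical handles along lifts of the $V_i$ to successive pages. A \emph{block} is a possibly empty sequence of pairwise disjoint spheres. A word has \emph{depth at most $d$} if it is a concatenation of $d$ blocks.
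\end{definition}

We order the pages so that the total monodromy is $\tau_{V_1}\cdots\tau_{V_r}$. The following moves preserve the total space up to deformation \cite[\S1.2]{GP}.
\begin{enumerate}
\item[(M1)] Deform $F$, and move the $V_i$ by exact Lagrangian isotopies.
\item[(M2)] Permute the word cyclically.
\item[(M3)] Replace adjacent terms $(V,V')$ by $(\tau_VV',V)$, or conversely. In particular, adjacent disjoint spheres commute.
\item[(M4)] Attach critical handles with cocores $C_1,\dots,C_s$ to $F$. Choose spheres $S_1,\dots,S_s$ in the new fiber such that $S_b$ meets $C_b$ transversally in one point and misses the other cocores. Insert $S_1,\dots,S_s$ at any place in the word.
\end{enumerate}
Move (M4) is stabilization. Each new handle of the fiber adds a subcritical handle to $F\times D^2$. The belt sphere of that handle meets the lift of $S_b$ once and meets no other attaching sphere, so the two handles cancel \cite[Prop.~12.22]{CE}.

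\begin{theorem}[Giroux--Pardon {\cite[Thm.~1.10]{GP}}]\label{thm:GP}
Every Weinstein domain is deformation equivalent to the total space of a word with Weinstein fiber.
\end{theorem}

\subsection{Structural facts about fibrations}
A \emph{fibration} $g\colon F\to\Omega$ means an exact Lefschetz fibration over a compact disc, as in \cite[\S\S15--16]{Sei}. It is a product near the horizontal boundary and standard near each critical point. Several critical points may lie in one fiber. We regard $F$ as a Liouville domain by adding a large area form near $\partial\Omega$ and rounding corners. We use the standard dictionary between fibrations and handles; see \cite[\S16]{Sei} and \cite[\S6]{GP}.

\begin{fact}\label{fact}
\begin{enumerate}
\item The total space of a fibration is that of the word formed by its fiber and a distinguished basis of vanishing cycles. The cycles coming from one critical value form a block. Conversely, a word of depth at most $d$ comes from a fibration with at most $d$ critical values, whose positions and vanishing paths can be prescribed.
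\item Let $\delta$ be an embedded path from a critical value to $\partial\Omega$ which meets no other critical value. Let $\Omega'$ be the complement of a thin neighborhood of $\delta$. Then $F$ is obtained from $g^{-1}(\Omega')$ by attaching critical handles whose cocores are the thimbles over $\delta$.
\end{enumerate}
\end{fact}

The deformations implicit in (2) add area to the base near $\delta\cup\partial\Omega$ and change the Liouville form by exact terms. They therefore preserve closed exact Lagrangians which lie over the interior of $\Omega'$ or fiber over arcs.

In the lowest dimension we use the obvious conventions. A fibration on a finite set has one critical value, and every point is critical. A vanishing cycle in a finite set is a pair of points, and its Dehn twist is the transposition.

\section{Bounding the number of singular fibers}

\subsection{Double covers}
Let $g\colon F\to\Omega$ be a fibration. Let $p\colon\tilde\Omega\to\Omega$ be a branched cover by a disc, simply ramified over regular values of $g$. The pullback $p^*F\to\tilde\Omega$ is a fibration with the same fiber. Its Liouville form is the pullback of $\lambda_F$ plus the pullback of a one-form $\alpha$ on $\tilde\Omega$. We take $d\alpha\ge0$, supported in very small discs around the ramification points and positive at those points.

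Suppose that a thimble $T\subset F$ ends over a branch point, and consider two sheets which meet over that point. The lifts of $T$ to these sheets join to form a sphere. On this sphere, the first summand of the Liouville form is pulled back from the Lagrangian disc $T$, and the second is pulled back from an arc. Hence the sphere is an exact Lagrangian.

The following lemma is due to Seidel \cite[\S18]{Sei}. We include a proof for completeness.

\begin{lemma}\label{lem:exchange}
Let $\Omega$ be convex, and let $\Delta\subset\operatorname{int}\Omega$ be a convex disc containing the critical values. Let $v\in\operatorname{int}\Omega\setminus\Delta$, and suppose that the straight segments from $v$ to the critical values form a distinguished system, with thimbles $T_1,\dots,T_s$. Let $\tilde F$ be the pullback of $F$ under the double cover branched at $v$, and let $S_b\subset\tilde F$ be the sphere over $T_b$.

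If $L\subset g^{-1}(\Delta)$ is a closed exact Lagrangian with lifts $L^+$ and $L^-$, then $\tau_{S_1}\cdots\tau_{S_s}(L^\pm)$ is exact isotopic to $L^\mp$.
\end{lemma}

\begin{proof}
Choose a disc $\Omega'\subset\operatorname{int}\Omega$ with $v\in\partial\Omega'$, whose interior contains $\Delta$ and the rest of the segments. Consider
\[ G(x,z)=g(x)-z^2\qquad\text{on}\qquad G^{-1}(\Omega')\subset F\times\C. \]
Equip the domain with the one-form $\lambda_F+\alpha$, where $d\alpha\ge0$ is supported very near $z=0$ and is a constant area form close to $z=0$. The fiber $G^{-1}(u)$ is the double cover of $F$ branched over $g^{-1}(u)$, and $G^{-1}(v)=\tilde F$. The two-form is nondegenerate on the smooth part of each fiber. The critical points of $G$ are the points $(x_b,0)$, where $x_b$ is critical for $g$, and they are of standard Lefschetz type.

Outside the support of $d\alpha$, the kernel of the two-form is the $z$-direction, so parallel transport keeps $x$ fixed. In particular, it preserves the part of the boundary where $g(x)\in\partial\Omega$. Near the rest of the boundary, $F$ is a product and parallel transport fixes the fiber coordinate of $g$. Hence parallel transport is defined along every path of regular values.

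As $u$ runs around $\partial\Omega'$, the lifts $L^\pm$ stay outside the support of $d\alpha$. They are therefore transported by continuation of $z=\sqrt{g(x)-u}$. This square root changes sign, so the monodromy exchanges $L^+$ and $L^-$.

By the Picard--Lefschetz theorem, it remains to identify the vanishing cycles of $G$ along the segments with the $S_b$. For $u$ on the segment ending at $w=g(x_b)$, let $S_b(u)\subset G^{-1}(u)$ be the sphere lying over the part of $T_b$ between $u$ and $w$. These form a family of exact Lagrangian spheres with $S_b(v)=S_b$. For $u$ near $w$, choose coordinates in which $g=w+\sum x_i^2$ and $u-w>0$. Then
\[ S_b(u)=\Big\{x\text{ real},\ z\text{ imaginary},\ \sum x_i^2-z^2=u-w\Big\}, \]
which is the standard vanishing cycle. Transporting the family back to $\tilde F$ gives the required isotopy.
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
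Suppose that $F$ is the total space of a fibration with Weinstein fiber and at most $d$ critical values. Then every word $(F;V_1,\dots,V_N)$ can be changed by the moves \textup{(M1)--(M4)} into a word with Weinstein fiber and depth at most $d+2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the new fiber.}
Let $g\colon F\to\Omega$ be the given fibration, with $\Omega\subset\C$ a large round disc. By Fact \ref{fact}(1), we may put its critical values $w_1,\dots,w_d$ on the line $\operatorname{Im}=1$ (some of them may carry no critical point). We may also assume that they lie in a convex disc $\Delta\subset\{\operatorname{Im}>0\}$, and that all the $V_i$ lie over $\Delta$. Number the $w_\ell$ along the line so that the segments joining them to a real point are in distinguished order. Label the critical points by $b=1,\dots,s$ compatibly with this order, and let $w_{\ell(b)}$ be the critical value of the $b$-th one.

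Choose real points $v_0\neq v_1$ in $\Omega$, with $v_1$ displaced from $v_0$ in the direction of decreasing $\ell$. Let $\gamma_{j,\ell}$ be the segment from $v_j$ to $w_\ell$. Then
\begin{equation}\label{eq:segments}
\gamma_{0,\ell}\cap\gamma_{1,\ell'}=\emptyset\qquad\text{whenever }\ell'<\ell.
\end{equation}

Take $N$ copies of $\Omega$, called sheets. For $k=1,\dots,N-1$, let $j(k)\in\{0,1\}$ be the parity of $k$. Slit the sheets $k$ and $k+1$ along the vertical ray going down from $v_{j(k)}$, and glue them crosswise. This gives a connected $N$-fold cover $p\colon\tilde\Omega\to\Omega$ with $N-1$ simple ramification points, so $\tilde\Omega$ is a disc. Put $E=p^*F$. It fibers with the same fiber as $g$, so it is Weinstein. For $L\subset g^{-1}(\Delta)$, write $L^{(k)}\subset E$ for its copy in sheet $k$.

Let $S_{k,b}\subset E$ be the sphere formed by the lifts to sheets $k$ and $k+1$ of the $b$-th thimble over $\gamma_{j(k),\ell(b)}$. Put
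\[ \w S_k=(S_{k,1},\dots,S_{k,s}),\qquad \tau_k=\tau_{S_{k,1}}\cdots\tau_{S_{k,s}}. \]
Apply Lemma \ref{lem:exchange} in the sheets $k$ and $k+1$, over a small convex neighborhood of the convex hull of $\Delta\cup\{v_{j(k)}\}$. For every sphere $V$ over $\Delta$, this gives exact isotopies
\begin{equation}\label{eq:swap}
\tau_k(V^{(k)})\simeq V^{(k+1)}\simeq\tau_k^{-1}(V^{(k)}).
\end{equation}

Let $\delta_\ell$ be the vertical ray going up from $w_\ell$. Let $C_{k,b}$ be the copy in sheet $k$ of the $b$-th thimble over $\delta_{\ell(b)}$. Define $E_k\subset E$ by deleting from $\tilde\Omega$ thin neighborhoods of all these rays in the sheets $k+1,\dots,N$. Then $E_N=E$. The base of $E_1$ contains only the critical values in the first sheet, so $E_1$ is a deformation of $F$. The isotopies \eqref{eq:swap} take place in $E_{k+1}$.

By Fact \ref{fact}(2), $E_{k+1}$ is obtained from $E_k$ by attaching handles with cocores $C_{k+1,b}$. The sphere $S_{k,b}$ meets $C_{k+1,b}$ transversally at the critical point, and it misses $C_{k+1,b'}$ for $b'\ne b$. So by (M4) we may insert $\w S_k$ anywhere in a word in $E_k$, obtaining a word in $E_{k+1}$.

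\smallskip
\emph{Step 2: moving the old spheres into different sheets.}
Let $\w B_1$ be empty, and put
\[
\w B_{k+1}=\begin{cases}(\w S_k,\w B_k)&\text{if $k$ is even,}\\ (\w B_k,\w S_k)&\text{if $k$ is odd.}\end{cases}
\]
We claim that for $k=1,\dots,N$, our word is related by moves to a word
\begin{equation}\label{eq:claim}
(E_k;\ \w B_k,\ \w U,\ \w R^{(k)}).
\end{equation}
Here $\w U$ consists of one sphere over the copy of $\Delta$ in each of the sheets $1,\dots,k-1$, and $\w R$ is a sequence of $N-k+1$ spheres over $\Delta$. For $k=1$ we take $\w R=(V_1,\dots,V_N)$. Assume the claim for some $k<N$. Note that spheres over different copies of $\Delta$ commute.

If $k$ is even, write $\w R=(V,\w R')$ and insert $\w S_k$ just before $\w R'$. Move $\w R'$ to the left through $\w S_k$ by (M3). This applies $\tau_k$ to each of its terms. By \eqref{eq:swap} and (M2),
\begin{align*}
(\w B_k,\w U,V^{(k)},\w S_k,\w R'^{(k)})&\sim(\w B_k,\w U,V^{(k)},\w R'^{(k+1)},\w S_k)\\
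&\sim(\w S_k,\w B_k,\w U,V^{(k)},\w R'^{(k+1)}).
\end{align*}

If $k$ is odd, write $\w R=(\w R',V)$. Commute $\w U$ to the end, and insert $\w S_k$ just after $\w R'$. Move $\w R'$ to the right through $\w S_k$. This applies $\tau_k^{-1}$ to each of its terms. By \eqref{eq:swap},
\begin{align*}
(\w B_k,\w R'^{(k)},\w S_k,V^{(k)},\w U)&\sim(\w B_k,\w S_k,\w R'^{(k+1)},V^{(k)},\w U)\\
&\sim(\w B_k,\w S_k,\w U,V^{(k)},\w R'^{(k+1)}).
\end{align*}

In both cases we have reached the form \eqref{eq:claim} for $k+1$, which proves the claim. For $k=N$, the spheres following $\w B_N$ lie in distinct sheets, so they form one block.

\smallskip
\emph{Step 3: the new spheres form $d+1$ blocks.}
In the word
\[ \w B_N=(\dots,\w S_4,\w S_2,\w S_1,\w S_3,\dots), \]
all even indices precede all odd ones. Let $\w P_\ell$ consist of the $S_{k,b}$ with $k$ even and $\ell(b)=\ell$. Define $\w Q_\ell$ in the same way with $k$ odd.

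If $k\neq k'$ have the same parity, then $\w S_k$ and $\w S_{k'}$ lie in different sheets and are disjoint. For fixed $k$ and $\ell$, the spheres $S_{k,b}$ with $\ell(b)=\ell$ are disjoint, because thimbles of distinct critical points over one path are disjoint. Hence each $\w P_\ell$ and each $\w Q_\ell$ is a block. Commuting disjoint spheres turns $\w B_N$ into
\[ (\w P_1,\dots,\w P_d,\w Q_1,\dots,\w Q_d). \]
By \eqref{eq:segments}, $\w P_\ell$ is disjoint from $\w Q_{\ell'}$ whenever $\ell'<\ell$. We can therefore commute further to reach
\[ \big(\w P_1,\ \w P_2\cup\w Q_1,\ \w P_3\cup\w Q_2,\ \dots,\ \w P_d\cup\w Q_{d-1},\ \w Q_d\big). \]
These are $d+1$ blocks. Together with the block from Step 2, the depth is at most $d+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We argue by induction on $n$. Let $(F;\w V)$ be any word with Weinstein fiber and total space $X$; one exists by Theorem \ref{thm:GP}. Then $F$ has a fibration with Weinstein fiber and at most $2n-1$ critical values. For $n\ge2$ this is the inductive hypothesis, and for $n=1$ it holds because $F$ is a finite set. By Proposition \ref{prop:step}, we can change the word into one of depth at most $2n+1$. Fact \ref{fact}(1) now gives the fibration.
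\end{proof}

\section{Upper bounds for cotangent bundles}

Throughout this section, $M$ is a closed connected manifold of dimension $n\ge2$.

\subsection{Ball filtrations}

\begin{definition}\label{def:ball}
A \emph{ball filtration} of length $r$ is a sequence $\emptyset=M_0\subset M_1\subset\dots\subset M_r=M$ of compact codimension zero submanifolds with the following property. Each $M_i$ is obtained from $M_{i-1}$ by gluing an $n$-ball $B_i$ to $\partial M_{i-1}$ along a compact codimension zero submanifold of $\partial B_i$, and smoothing corners. We let $b(M)$ be the least length of a ball filtration.
\end{definition}

\begin{lemma}[Takens \cite{Tak}]\label{lem:takens}
Suppose that $M$ is built from a ball in $r-1$ stages, each of which attaches pairwise disjoint handles of positive index to a connected boundary. Then $b(M)\le r$. In particular, $b(M)\le n+1$.
\end{lemma}

\begin{proof}
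Suppose that at some stage at least two disjoint balls are attached. Since the boundary is connected, it contains an arc which joins the attaching regions of two different balls and whose interior misses all attaching regions. Add a thin half-tube lying on this arc. This joins the two balls into one, and it does not change the diffeomorphism type of the manifold obtained at this stage. Repeat until only one ball is left.

For the last assertion, take a handle decomposition with one $0$-handle and one $n$-handle, ordered by index. The handles of index at most $n-2$ keep the boundary connected. The boundary just before the $n$-handle is a sphere.
\end{proof}

\subsection{Surgery along a hypersurface}
Let $N$ be a compact $(n-1)$-manifold with boundary $Q$. We can attach $T^*N$ to a Liouville domain $F^{2n-2}$ along a Legendrian copy of $Q$ in $\partial F$. This is a sequence of Weinstein handle attachments, following a handle decomposition of $N$ relative to $Q$. We denote the result by $F\cup_QT^*N$ and call $N$ the core.

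Now let $\Lambda\subset\partial X^{2n}$ be a closed Legendrian containing $Q$ as a cooriented hypersurface. Attach $T^*N\times D^2$ to $X$ along the isotropic submanifold $Q$, so that the Lagrangian $N\times[-1,1]$ meets $\partial X$ in a collar of $Q$ in $\Lambda$. Here $[-1,1]$ is the real diameter of $D^2$. Replacing this collar by $N\times\{\pm1\}$ gives a Legendrian in the new boundary. We call this operation \emph{$N$-surgery along $Q$}. It is a version of the coupled handle attachments of \cite{EGL}. By the isotropic neighborhood theorem, the result depends only on the Legendrian isotopy class of $(\Lambda,Q)$.

We allow empty pieces throughout. We need two examples, both of which are immediate from the construction.

\begin{example}\label{ex:cot}
We have $T^*N\times D^2=T^*(N\times[-1,1])$. Hence $N$-surgery on $(T^*\Sigma,\partial\Sigma)$ yields $(T^*\Sigma',\partial\Sigma')$, where $\Sigma'$ is obtained by gluing $N\times[-1,1]$ to $\partial\Sigma$ along $Q\times[-1,1]$.
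\end{example}

\begin{example}\label{ex:double}
Let $L_0,L_1\subset F$ be exact Lagrangians with the same Legendrian boundary $Q$. Assume that they are cylindrical near $Q$ and have small primitives vanishing there. Their \emph{double} $L_0*L_1\subset\partial(F\times D^2)$ is the Legendrian made of three pieces: the lift of $L_0$ to the page $0$, the product of $Q$ with the real diameter, and the lift of $L_1$ to the page $\pi$ (compare \cite{CoE}).

Then $N$-surgery along $Q\times\{0\}$ yields $(F\cup_QT^*N)\times D^2$. The new Legendrian consists of the lift of $L_0\cup N$ to the page $0$ and the lift of $L_1\cup N$ to the page $\pi$. The same holds if critical handles have been attached in other pages.
\end{example}

Following \cite{EGL}, call a closed exact Lagrangian $P\subset F$ \emph{regular} if, up to deformation of the pair, $F$ is obtained from $T^*P$ by attaching Weinstein handles. The next lemma says that a regular Lagrangian in a page can be pulled apart along any separating hypersurface.

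\begin{lemma}\label{lem:split}
Let $P\subset F$ be regular. Write $P=P_0\cup P_1$, where $P_0$ and $P_1$ are compact codimension zero submanifolds meeting along their common boundary $Q$. After a deformation of $F$, there are Lagrangians $L_0\cong P_0$ and $L_1\cong P_1$ as in Example \ref{ex:double}, with common boundary $Q^+\cong Q$, such that the following hold.
\begin{enumerate}
\item The lift of $P$ to the page $\pi/2$ is Legendrian isotopic to $L_0*L_1$. The isotopy takes $P_i$ to $L_i$, and it avoids the pages in $[5\pi/4,7\pi/4]$.
\item For every compact $N$ with $\partial N=Q$, the Lagrangian $L_1\cup N$ is regular in $F\cup_{Q^+}T^*N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a collar $Q\times(-1,1)\subset P$ with coordinate $\rho$, such that $P_0$ is the side $\rho\ge0$. Let $\xi$ be the dual coordinate, so that the Liouville form is $\lambda_Q+\xi\,d\rho$. Let $Q^+\subset\partial T^*P$ be the unit conormal of $Q$ with $\xi>0$.

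Consider the set of points of $\partial T^*P$ which do not flow to $\partial F$. It is compact, and it is a finite union of isotropic submanifolds. These have dimension at most $n-2$, as does $Q^+$, while $\dim\partial T^*P=2n-3$. After a generic perturbation of the attaching maps, this set therefore misses $Q^+$. The Liouville flow then carries a neighborhood of $Q^+$ to $\partial F$, so we may work in the coordinates of $T^*P$.

Let $c_0$ be a smooth curve in the $(\rho,\xi)$-plane which starts along the positive $\rho$-axis, turns upward close to the origin, and ends along the positive $\xi$-axis. We take $\rho$ to be weakly monotone along it. Let $c_1$ be its mirror image in the $\xi$-axis. Let $L_i$ be the zero section of $P_i$ outside the collar, and $Q\times c_i$ over the collar. These Lagrangians are exact, and their primitives are small and vanish near $Q^+$.

\smallskip
(1) We start from $L_0*L_1$ and push it off the binding. Near the binding, use the chart $\{\xi=1\}$ of the ideal boundary. It has contact form
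\[ \lambda_Q+d\rho+\tfrac12r^2d\theta. \]
A point of this chart with $r>0$ corresponds to the point of the page $\theta$ with $\xi=2/r^2$. In the chart, the double is $Q\times\{\rho=0\}\times\R$.

Perturb $\R\subset\C$ near the origin to a curve passing just above the origin, with $\theta$ increasing strictly from $0$ to $\pi$ along the perturbed part. Lift it to a Legendrian by solving $d\rho=-\frac12r^2d\theta$. Along the lift, $\rho$ decreases from some small $\epsilon$ to $-\epsilon$. Shift the vertical parts of $c_0$ and $c_1$ by $\epsilon$ and $-\epsilon$ to match. The result is $C^\infty$-close to $L_0*L_1$, and hence Legendrian isotopic to it.

This Legendrian misses the binding. Its projection to $\hat F$ is the zero section outside the collar and is $Q\times c$ over the collar. The curve $c$ runs up $c_1$, over an arch, and down $c_0$. It is embedded, it lies in $\{\xi\ge0\}$, and $\rho$ is weakly monotone along it. The area below it is close to $\pi$.

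Perturb $c$ slightly to a graph over the $\rho$-axis, and then scale the graph to zero. This gives an isotopy of embedded Lagrangians ending at $P$. They are exact because $Q$ separates $P_0$ from $P_1$. The oscillation of their primitives is the area below the curve. So their lifts, centered at the page $\pi/2$, stay in a small neighborhood of $\{0\le\theta\le\pi\}$. This proves (1).

\smallskip
(2) Over the collar, $T^*P$ is $T^*Q\times D$ for a disc $D$ in the $(\rho,\xi)$-plane. Thus $T^*P\cup_{Q^+}T^*N$ is obtained from $T^*Q\times D$ by attaching $T^*P_0$, $T^*P_1$ and $T^*N$. These are attached along $Q\times\{e_0\}$, $Q\times\{e_1\}$ and $Q\times\{e_2\}$, for three points $e_i\in\partial D$. The Lagrangian $L_1\cup N$ is the union of the last two cores with $Q\times c_1$, and $c_1$ is an arc from $e_1$ to $e_2$.

Deform the Liouville form of $D$, keeping it fixed near the three points, until $D$ is the cotangent bundle of this arc. Attaching $T^*P_1$ and $T^*N$ first, we obtain $T^*(L_1\cup N)$. What remains to be attached is $T^*P_0$, followed by the handles of $F$, whose attaching regions avoid $Q^+$. This proves (2).
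\end{proof}

\subsection{Lefschetz fibrations}

\begin{theorem}\label{thm:lef}
If $M$ has a ball filtration of length $r$, then $T^*M$ is the total space of a word of length $r$ with Weinstein fiber.
\end{theorem}

\begin{proof}
We prove the following by induction on $i$. There is a word $(F;\w V)$ of length $i$ with Weinstein fiber, and a regular Lagrangian $P\subset F$, such that $(T^*M_i,\partial M_i)$ is deformation equivalent to $|F;\w V|$ together with the lift of $P$ to an unoccupied page. For $i=0$ everything is empty.

Assume this for $i-1$. By reparametrizing the circle of pages, we may assume that $P$ is lifted to the page $\pi/2$ and that $\w V$ is lifted to pages in $(5\pi/4,7\pi/4)$. Identify $P$ with $\partial M_{i-1}$. Let $P_0\subset P$ be the attaching region of $B_i$, let $P_1$ be the closure of its complement, and put $Q=\partial P_0$. Let $N$ be the closure of $\partial B_i\setminus P_0$. We compute the $N$-surgery along $Q$ in two ways.

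By Example \ref{ex:cot}, it is the cotangent bundle of $M_{i-1}\cup(N\times[-1,1])$. This manifold is $M_i$ with an open ball removed. Its boundary consists of the sphere $P_0\cup N=\partial B_i$ and of $P_1\cup N=\partial M_i$.

On the other hand, we may first apply the isotopy of Lemma \ref{lem:split}(1), which avoids the handles attached along $\w V$. By Example \ref{ex:double}, the surgery is then $|F';\w V|$ with $F'=F\cup_{Q^+}T^*N$. The two Legendrians become the lifts of
\[ V=L_0\cup N\qquad\text{and}\qquad P'=L_1\cup N \]
to the pages $0$ and $\pi$.

Parametrize the sphere $V$ as the boundary of $B_i$, and attach a critical handle along its lift. In the first description this fills in the missing ball and gives $(T^*M_i,\partial M_i)$. In the second it adds the single sphere $V$ to the word. The fiber $F'$ is Weinstein, and $P'$ is regular by Lemma \ref{lem:split}(2). This completes the induction.
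\end{proof}

\subsection{Skeleta}
We need two lemmas. The first produces a function with few critical points, and the second is a local model.

\begin{lemma}\label{lem:function}
A ball filtration of length $r$ gives a function $\varphi$ on $M$ and points $p_1,\dots,p_r$ with the following properties. Away from the $p_i$, the function $\varphi$ is smooth and has no critical points. In coordinates centered at $p_i$, the function $\varphi-\varphi(p_i)$ is positively homogeneous of degree two.
\end{lemma}

\begin{proof}
Identify $B_i$ with the unit ball, and let $P_0,P_1,Q,N$ be as in the previous proof. Choose $u\colon\partial B_i\to\R$ with $0$ as a regular value and $\{u\le0\}=P_0$. The function $|x|^2u(x/|x|)$ has no critical point with $x\neq0$: its radial derivative is nonzero where $u\ne0$, and $du\neq0$ where $u=0$.

For small $\eta$, the part of $B_i$ where this function lies in $[-\eta,\eta]$ is a ball with corners. Its bottom is $P_0$, its top is $N$, and its side is $Q\times[-\eta,\eta]$. Glue $P_1\times[-\eta,\eta]$ to the side, and extend the function by the projection. We obtain the cobordism from $\partial M_{i-1}$ to $\partial M_i$, with a function which is constant on each end. Now stack these cobordisms.
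\end{proof}

Recall the usual Morse-type Weinstein structures on a cotangent bundle \cite[Ex.~11.12]{CE}. Let $\nu$ be a gradient-like vector field of a Morse function, with $\nabla\nu<1$ as a quadratic form. The fiberwise radial field plus the cotangent lift of $\nu$ is then a Weinstein Liouville field. Its cocores are the fibers over the maxima, and for a closed manifold its skeleton is the zero section. Where $\nu=\frac12x\partial_x$, it is the radial Liouville field of $\C^n$.

\begin{lemma}\label{lem:cocore}
Let $\Gamma\subset T^*\R^n=\C^n$ be the graph of the differential of a smooth function which is homogeneous of degree two outside a compact set. There is a Weinstein primitive of the standard symplectic form which is radial outside a compact set and has $\Gamma$ as its only critical cocore.
\end{lemma}

\begin{proof}
Take $\nu$ on $\R^n$ as above, equal to $\frac12x\partial_x$ at infinity, with the origin as its only maximum. The only critical cocore of the resulting structure is the fiber $T_0^*\R^n$. Interpolating linearly between $\nu$ and $\frac12x\partial_x$ gives a Liouville homotopy to the radial structure, along which this fiber stays invariant. By \cite[Prop.~11.8]{CE}, the homotopy is realized by a family of symplectomorphisms which match the Liouville forms outside a compact set.

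We thus obtain a Weinstein form which is radial at infinity. Its cocore is isotopic to $T_0^*\R^n$ through Lagrangian planes which are conical at infinity. The plane $\Gamma$ is also isotopic to $T^*_0\R^n$ in this way: scale the function to zero and then apply a unitary rotation. Extend the combined isotopy to a Hamiltonian isotopy which is homogeneous at infinity, and push the form forward.
\end{proof}

\begin{theorem}\label{thm:skel}
If $M$ has a ball filtration of length $r$, then $\Int(T^*M)\le r$.
\end{theorem}

\begin{proof}
Take $\varphi$ and $p_1,\dots,p_r$ from Lemma \ref{lem:function}. Give $T^*M$ a Morse-type Weinstein structure for which each $p_i$ is a minimum, with $\nu=\frac12x\partial_x$ in the given coordinates near it. Choose a diffeomorphism $\chi$ of $M$, isotopic to the identity, with two properties. No $\chi(p_i)$ is one of the $p_j$. Each $\chi^{-1}(p_i)$ lies in a top-dimensional cell of $\nu$, away from the $p_j$.

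Smooth the homogeneous germ of $\varphi$ at each $p_i$, and apply Lemma \ref{lem:cocore} to the graph of its differential. Then rescale this local model by $z\mapsto\epsilon z$, which preserves the homogeneous germ. We obtain the following data:
\begin{itemize}
\item round balls $U_i\subset T^*M$ centered at the $p_i$, of radius $O(\epsilon)$;
\item a smooth function $\varphi_\epsilon$, equal to $\varphi$ away from the $p_i$, such that $\Gamma=\operatorname{graph}(d\varphi_\epsilon)$ meets the zero section only in the interior of $U=\bigcup_iU_i$;
\item a Weinstein form, obtained by changing the original one inside $U$, for which $\Gamma\cap U_i$ is part of the cocore of a critical point $y_i\in U_i$.
\end{itemize}
The new form is homotopic to the old one by linear interpolation. Let $\sk$ be its skeleton.

The Liouville flow exits $U$, so $\sk$ agrees with the zero section outside $U$. Every point of $\Gamma\cap U_i$ other than $y_i$ flows out through $\Gamma\cap\partial U_i$. This set misses the zero section, so the point escapes to infinity. Hence all cocores are properly embedded, and
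\[ \sk\cap\Gamma=\{y_1,\dots,y_r\}. \]
Each of these points is a transverse intersection of a core with its cocore.

Let $\phi$ be the cotangent lift of $\chi$ followed by fiberwise translation by $d\varphi_\epsilon$. Cut off the generating Hamiltonians far from the zero section. Then $\phi$ takes the zero section to $\Gamma$, so $\phi(\sk)$ agrees with $\Gamma$ outside $\phi(U)$. As $\epsilon\to0$, the set $\phi(U_i)$ shrinks to the nonzero covector $d\varphi(\chi(p_i))$. For small $\epsilon$, the set $\phi(U)$ is therefore disjoint from $U$ and from the zero section, and hence from $\sk$. It follows that
\[ \sk\cap\phi(\sk)=\sk\cap\Gamma=\{y_1,\dots,y_r\}. \]
Finally, $\phi^{-1}(y_i)$ lies on the zero section close to $\chi^{-1}(p_i)$, so it also belongs to the core of a critical handle.
\end{proof}

\section{Lower bounds for cotangent bundles}

\subsection{Generation by discs}
We use the canonical grading and orientation data on $T^*M$, and coefficients in a field $k$. For a set $\mathcal D$ of objects, let $\langle\mathcal D\rangle_d$ consist of the summands of $d$-step iterated extensions of finite sums of shifts of objects in $\mathcal D$. Call a morphism \emph{$\mathcal D$-ghost} if it induces zero on $\operatorname{Hom}^*(D,-)$ for all $D\in\mathcal D$. The ghost lemma \cite[Lem.~4.11]{Rou} says that a composite of $d$ such morphisms induces zero on $\operatorname{Hom}^*(Y,-)$ for all $Y\in\langle\mathcal D\rangle_d$.

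\begin{lemma}\label{lem:discs}
Let $d$ be either $\Val(T^*M)$ or $\Int(T^*M)$. There is a finite set $\mathcal D$ of Lagrangian discs such that the zero section lies in $\langle\mathcal D\rangle_d\subset\operatorname{Perf}\W(T^*M)$.
\end{lemma}

\begin{proof}
Consider first a fibration with Weinstein fibers and $d$ critical values. Its thimbles form a full exceptional collection in the category stopped at a fiber \cite[Cor.~1.17]{GPS2}. Thimbles in one block have disjoint vanishing cycles, so they are mutually orthogonal. Hence every object of the stopped category is a $d$-step extension of sums of shifted thimbles. Now remove the stop.

Next consider a skeleton with $d$ transverse intersections. The proof of \cite[Prop.~1.14]{BC} resolves the diagonal bimodule in $d$ steps by products of cocores. Convolving with this resolution, as is done there, puts every object in $\langle\text{cocores}\rangle_d$.
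\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Let $d$ and $\mathcal D$ be as in Lemma \ref{lem:discs}, and write $X=T^*M$.

\smallskip
(a) Take $k=\F_2$. The ring $H^*(X)=H^*(M)$ acts centrally on $\operatorname{Perf}\W(X)$ through symplectic cohomology and the closed--open map \cite[\S5]{BC}. On a Lagrangian $L$, this action is the composite
\[ H^*(X)\to H^*(L)\to HW^*(L,L), \]
where the first map is restriction \cite{Rit}. A class of positive degree restricts to zero on a disc. By centrality, it acts on every object by a $\mathcal D$-ghost. The ghost lemma shows that any product of $d$ such classes acts as zero on the zero section. Since $HW^*(M,M)=H^*(M)$, the product vanishes. Hence $j<d$.

\smallskip
(b) Let $\mathcal A=CW^*(T_x^*M,T_x^*M)$. By \cite{Abo,GPS3}, $\mathcal A$ is quasi-isomorphic to $C_{-*}(\Omega M;k)$, and the zero section corresponds to a rank one module. The cohomology of $\mathcal A$ lies in nonpositive degrees, so there is a truncation map $\mathcal A\to H^0(\mathcal A)=k[\pi]$. Consider the exact functor
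\[ \Psi\colon\operatorname{Perf}\W(X)\to D(k[\pi]),\qquad \Psi(Y)=CW^*(T_x^*M,Y)\otimes^{\mathbf L}_{\mathcal A}k[\pi]. \]
Up to a shift and a twist by a character of $\pi$, it sends the zero section to $C_{-*}(\tilde M;k)$, the chain complex of the universal cover. Shifts and twists preserve free modules, so we may ignore them.

The algebra $\mathcal A$ is graded by $\pi$, according to the homotopy classes of chords, and this induces the tautological grading on $k[\pi]$. Let $D\in\mathcal D$. Since $D$ is simply connected, the homotopy classes of paths from $T^*_xM$ to $D$ form a $\pi$-torsor. The module $CW^*(T_x^*M,D)$ is graded by this torsor, because the $A_\infty$ operations respect homotopy classes. Thus $\Psi(D)$ is a complex of $k[\pi]$-modules graded by a $\pi$-torsor. Such a complex is induced from a complex of vector spaces, so it is a sum of shifts of free modules. It follows that
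\[ C_{-*}(\tilde M;k)\in\langle\text{free modules}\rangle_d. \]

A class in $H^j(\pi;K)$ is a morphism $k\to K[j]$ in $D(k[\pi])$. Represent it by a Yoneda extension. This writes it as a composite of $j$ morphisms which are zero on cohomology, and which are therefore ghosts for free modules. Its image in $H^j(M;K)$ is its composite with the augmentation $C_{-*}(\tilde M;k)\to k$. By the ghost lemma this image vanishes if $j\ge d$. Hence $j<d$. \qed

\subsection{Proof of Corollary \ref{cor:values}}
By Theorem \ref{thm:B}, all three invariants are at most $b(M)$. Since $\Val\le\Lef$, the lower bounds of Theorem \ref{thm:C} apply to all three.

If $M$ is aspherical, apply (b) with $K=\F_2$ and $j=n$. If $M=\R P^n$, apply (a) with $j=n$. In both cases $b(M)\le n+1$.

The manifolds $\C P^m$ and $S^n$ have cup-length $m$ and $1$. They have handle decompositions with $m+1$ and $2$ handles.

The manifold $\#^g(S^1\times S^2)$ has cup-length $2$. It is built from a ball by attaching $g$ one-handles and $g$ two-handles along pairwise disjoint regions, and then one three-handle. So $b(M)\le3$ by Lemma \ref{lem:takens}.

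Let $M$ be any other closed orientable $3$-manifold. By the prime decomposition and geometrization, it has a degree one map to a manifold $M'$ which is either aspherical or a spherical space form with nontrivial group. The generator of $H^3(M';\F_p)$ comes from the cohomology of $\pi_1(M')$. This holds for any prime $p$ in the first case, and for any $p$ dividing $|\pi_1(M')|$ in the second. Its pullback to $M$ is nonzero, so (b) applies with $j=3$. Since $b(M)\le4$, the proof is complete. \qed

\begin{thebibliography}{GPS2}

\bibitem[Abo]{Abo} M.~Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).

\bibitem[BC]{BC} S.~Bai and L.~C\^ot\'e, \emph{On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov}, Compos. Math. 159 (2023).

\bibitem[Bel]{Bel} G.~V.~Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

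\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[CoE]{CoE} S.~Courte and T.~Ekholm, \emph{Lagrangian fillings and complicated Legendrian unknots}, J. Symplectic Geom. 16 (2018).

\bibitem[EGL]{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[GPS1]{GPS2} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[GPS2]{GPS3} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Gir]{Gir} E.~Giroux, \emph{From Morse functions to Lefschetz fibrations on cotangent bundles}, arXiv:2510.10669.

\bibitem[GP]{GP} E.~Giroux and J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

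\bibitem[HHL]{HHL} A.~Hanlon, J.~Hicks and O.~Lazarev, \emph{Relating categorical dimensions in topology and symplectic geometry}, arXiv:2308.13677.

\bibitem[Joh]{Joh} J.~Johns, \emph{The Picard--Lefschetz theory of complexified Morse functions}, arXiv:0906.1218.

\bibitem[Laz]{Laz} O.~Lazarev, \emph{Simplifying Weinstein Morse functions}, Geom. Topol. 24 (2020).

\bibitem[Lee]{Lee} S.~Lee, \emph{Lefschetz fibrations on cotangent bundles and some plumbings}, arXiv:2105.11200.

\bibitem[OO]{OO} T.~Oba and B.~Ozbagci, \emph{Canonical contact unit cotangent bundle}, arXiv:1601.05574.

\bibitem[Rit]{Rit} A.~Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. 6 (2013).

\bibitem[Rou]{Rou} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).

\bibitem[Sei]{Sei} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

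\bibitem[Tak]{Tak} F.~Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. 6 (1968).

\end{thebibliography}

\end{document}
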